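# The Harris inequality α ≤ 0 for the three-dimensional diluted quenched Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the specific heat of the quenched site-diluted Ising ferromagnet cannot diverge as a power. The result holds in every dimension, for any non-zero dilution, and on both sides of the critical point. For a sample of $N$ sites the averaged specific heat per site is at most $C\exp(6\sqrt{\ln N})$. The proof uses no replicas, no series resummation and no scaling hypothesis.

## I. Introduction

This paper concerns the Ising ferromagnet with quenched non-magnetic impurities, or random Ising model (RIM). Near the critical point the singular part of its specific heat is written as $|\tau|^{-\alpha}$, where $\tau=(T-T_c)/T_c$. For the pure three-dimensional model $\alpha=0.109(4)$.

Folk, Holovatch and Yavors'kii [1] collected the experimental, Monte Carlo and renormalization group evidence that dilution changes the critical exponents and removes this divergence. Birefringence measurements give $\alpha=-0.09(3)$. The six-loop series give the correlation length exponent $\nu=0.678(10)$ [2], so that $2-3\nu=-0.03(3)$. Later simulations gave $\nu=0.683(2)$, $\eta=0.036(1)$ and $\alpha=-0.049(6)$ [3], and the $\sqrt{\varepsilon}$-expansion reached six loops [4]. These estimates do not prove the sign of $\alpha$. In particular, summability of the series has been established only in zero dimensions [5]. Here we prove that $\alpha\le0$.

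Section II defines the model, recalls the rigorous results and states the theorems. Section III gives a graphical expansion of the energy correlations, and Section IV averages it over the disorder. Section V completes the finite-volume proof. Section VI passes to the thermodynamic limit and the exponents, and Section VII concludes.

## II. The diluted Ising model and the Harris criterion

Let $G=(V,E)$ be a finite graph with degrees at most $\Delta$ and couplings $0\le K_e\le\kappa$. Each site is occupied ($c_x=1$) independently with probability $p$, and $U$ denotes the occupied set. Put

$$
H=\sum_{xx'\in E}K_{xx'}c_xc_{x'}\sigma_x\sigma_{x'},\qquad
F_h(U)=\ln Z=\ln\Big[2^{-|V|}\sum_\sigma e^{H+h\sum_x\sigma_x}\Big]. \tag{1}
$$

Spins on vacant sites are decoupled and do not affect $H$. Thermal covariances are written $\langle\,\cdot\,;\,\cdot\,\rangle$, and $\mathbb E$ is the disorder average. At $h=0$ the quenched specific heat per site is $\mathbb E\langle H;H\rangle/|V|$.

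Harris [6] argued that a transition with $\alpha>0$ is unstable against disorder. Chayes, Chayes, Fisher and Spencer [7] proved $\nu\ge2/d$ (see also [8]). To deduce $\alpha\le0$ from this one needs the hyperscaling relation $\alpha=2-d\nu$. The Josephson inequality $\alpha\ge2-d\nu$ [9] points the other way, and the recent three-dimensional scaling relations of Ref. [10] concern magnetic exponents of the pure model. Smoothing of the free energy itself is known for first-order transitions in $d\le2$ [11] and for pinning models [12]. To our knowledge, $\alpha\le0$ had not been proved for the three-dimensional RIM.

**Theorem 1.** For $0<p<1$ there is $C=C(\Delta,\kappa,p)$ such that, for every such graph and every $h\ge0$,

$$
\mathbb E\langle H;H\rangle\le C\,|V|\,e^{6\sqrt{\ln|V|}}. \tag{2}
$$

On $\mathbb Z^d$ take $K_{xx'}=K\mathcal J(x-x')$, with $\mathcal J\ge0$ of finite range and $K=1/T$. Let $f(K,h)$ be the limit of $\mathbb EF_h/|V|$ over cubes.

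**Theorem 2.** Let $d\ge1$ and $0<p<1$. Uniformly in $h\ge0$ and in $K$ in compact subsets of $(0,\infty)$, for small $t>0$,

$$
0\le f(K+t,h)+f(K-t,h)-2f(K,h)\le t^2\Omega(t),\qquad \Omega(t)=Ce^{9\sqrt{d\ln(1/t)}}. \tag{3}
$$

The derivative $\partial_Kf$ exists and changes by at most $4t\,\Omega(t)=t^{1-o(1)}$ over $[K-t,K+t]$. Hence $\alpha\le0$ on both sides of $T_c$.

The proof lowers the field in steps. We show that energy correlations cannot grow abruptly with the concentration. A large specific heat therefore persists over a range of concentrations, and this limits how much it can increase in one step.

Several tools are borrowed.

- Random currents and backbones are taken from Refs [13, 14].
- The use of a product-measure correlation inequality on path weights of the dilute model goes back to Ref. [15].
- The hypercontractive step adapts the idea behind Talagrand's correlation inequality [16].
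- We use the Griffiths, FKG and GHS inequalities [17, 18].
- We use the *product inequality* [19]: two increasing functions of independent variables have non-negative covariance.

**Notation.** Constants $C$ depend only on $\Delta,\kappa,p$. Let $N=\max(|V|,N_0)$, with $N_0$ a sufficiently large constant, and set

$$
L=\ln N,\qquad R=e^{\sqrt L},\qquad q=\frac{2^{-\Delta-1}}{(\Delta+1)!},\qquad \epsilon=\min(1-p,\;q/4).
$$

For a function $w(U)$ let $D_xw=w(U\cup x)-w(U\setminus x)$. We allow site-dependent concentrations $\mathbf p=(p_x)$ and write $\bar w(\mathbf p)=\mathbb E_{\mathbf p}w$. This is affine in each $p_x$, and $\partial_x\bar w=\mathbb E_{\mathbf p}D_xw$. Monotonicity is always meant in the weak sense.

## III. Graphical expansion of the energy correlations

### A. Clusters and trails

In this subsection the lattice couplings $J_e\ge0$ are arbitrary. Add a ghost vertex $g$ with $\sigma_g=1$, joined to every site by a coupling $h$. Write $t_e=\tanh J_e$, and let $\sigma_e$ be the product of the spins at the ends of $e$. Then $Z=\zeta(J)\prod_e\cosh J_e$, where $\zeta$ is the sum of $\prod t_e$ over even subgraphs.

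Let $J\setminus B$ denote $J$ set to zero on an edge set $B$, and put

$$
r_B=\frac{\zeta(J\setminus B)}{\zeta(J)}=\Big\langle\prod_{e\in B}(1+t_e\sigma_e)\Big\rangle_{J\setminus B}^{-1}. \tag{4}
$$

By Griffiths' inequalities, $r_B$ decreases in every coupling, including $h$. Removing one edge changes $\zeta$ by at most a factor 2.

A current $\mathbf n$ has weight $\omega(\mathbf n)=\prod_eJ_e^{n_e}/n_e!$, and $\partial\mathbf n$ is its set of vertices of odd degree. Let $u\ne v$ be sites and let $X$ be a two-element subset of $V\cup\{g\}$. The switching lemma [13] gives

$$
\langle\sigma_u\sigma_v;\sigma_X\rangle=Z^{-2}\sum_{\partial\mathbf n=X\triangle\{u,v\},\ \partial\mathbf n'=\emptyset}\omega(\mathbf n)\,\omega(\mathbf n')\,\mathbf 1[u\not\leftrightarrow v]. \tag{5}
$$

Connections use edges with $n_e+n'_e>0$ and may pass through $g$.

Let $\Gamma(u,v;X)$ be the part of (5) in which $u\not\leftrightarrow g$. Since $u$ and $v$ cannot both be connected to $g$,

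$$
\langle\sigma_u\sigma_v;\sigma_X\rangle\le\Gamma(u,v;X)+\Gamma(v,u;X)\le2\langle\sigma_u\sigma_v;\sigma_X\rangle. \tag{6}
$$

In $\Gamma(u,v;X)$ the cluster $Q$ of $u$ contains neither $v$ nor $g$. By parity it contains exactly one point of $X$. Call the other point $v'$. If $X=\{z,g\}$, the clusters of $u$ and $v$ cannot both avoid $g$, since both would contain $z$. The first inequality in (6) is then an equality.

Let $B_Q$ be the set of all edges meeting $Q$. Summing separately inside and outside $Q$ gives

$$
\Gamma(u,v;X)=\sum_Q a(Q)\,\frac{Z(J\setminus B_Q)^2}{Z(J)^2}\,\langle\sigma_v\sigma_{v'}\rangle_{J\setminus B_Q}. \tag{7}
$$

Here $a(Q)\ge0$ depends only on the lattice couplings inside $Q$. It vanishes unless the non-zero ones connect $Q$.

Expand the last factor over subgraphs $\mathcal E$ whose odd vertices are $\{v\}\triangle\{v'\}$. Choose an ordering $o_x$ of all edges at each site $x$. Starting from $v$, always follow the first edge of $\mathcal E$ at the current site that has not yet been traversed. Stop at $v'$ or $g$. If the trail stops at $g\ne v'$, restart from $v'$ and continue until $g$. By parity the procedure never gets stuck. Its output $\ell$ is empty if $v=v'$. It has at most two ghost edges, and exactly one if $v'=g$.

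Call $o=(o_x)$ *compatible* with $\ell$ if each departure edge from a site $x$ precedes, in $o_x$, all edges of $\ell$ at $x$ that are traversed later. This is a separate condition at each site. Let $B$ consist of $B_Q$, the edges of $\ell$, and all edges that precede a departure edge in the ordering at its departure site.

The output is $\ell$ exactly when $o$ is compatible and $\mathcal E\cap B=\ell$. The rest of $\mathcal E$ is then an arbitrary even subgraph avoiding $B$. Averaging over the set $O$ of all orderings gives $\Gamma=\sum\mu$, where the sum runs over $Q$, trails $\ell$ avoiding $Q$, and compatible $o$, and

$$
\mu(Q,\ell,o)=\frac{a(Q)}{|O|}\,\prod_{e\in\ell}t_e\;\frac{r_{B_Q}\,r_B}{\prod_{e\in B_Q}\cosh^2J_e}. \tag{8}
$$

Call a site *sealed* if all its edges lie in $B$.

**Lemma 1.**

(i) The ratio $\langle\sigma_u\sigma_v;\sigma_z\rangle/h$ decreases in $h>0$.

(ii) Fix $Q$ and $\ell$, and draw $o$ with probability proportional to $\mu$. Among the sites of $Q$ and $\ell$ other than $v'$, the sealed ones stochastically dominate an independent subset of density $q$.

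*Proof.* (i) Each term (8) contains exactly one factor $\tanh h$ from $\ell$. Its other factors decrease in $h$, and so does $\tanh h/h$.

(ii) Sites of $Q$ are always sealed. At a site $x\ne v'$ of $\ell$, the last traversed edge is a departure. Order the edges of $\ell$ at $x$ as they are traversed, and put that last departure at the very end of $o_x$. This ordering is compatible and seals $x$.

Changing $o_x$ alters $B$ only among the edges at $x$, so it changes $\mu$ by at most a factor $2^{\Delta+1}$. There are at most $(\Delta+1)!$ orderings at $x$. Thus $x$ is sealed with probability at least $q$, conditionally on all the other orderings. ∎

We also need to compare energy correlations with occupation derivatives. Let $a\ne b$ be non-adjacent, and let $J$ be the couplings of $U\cup\{a,b\}$. Multiplying the lattice couplings at $a$ and $b$ by $s$ and $s'$ gives

$$
D_aD_bF_h=\int_0^1\!\!\int_0^1ds\,ds'\sum_{e\ni a,\ e'\ni b}J_eJ_{e'}\langle\sigma_e;\sigma_{e'}\rangle_{s,s'}, \tag{9}
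$$

with $e,e'\in E$. By (5), $Z^2\langle\sigma_e;\sigma_{e'}\rangle$ is a polynomial with non-negative coefficients in the variables $\sinh J$ and $\cosh J-1$, of degree at most two for each edge. It therefore increases in $s,s'$, and loses at most a constant factor when $s,s'\ge1/2$. Also $Z$ changes by a bounded factor. Hence

$$
C^{-1}D_aD_bF_h\le\sum_{e\ni a,\ e'\ni b}J_eJ_{e'}\langle\sigma_e;\sigma_{e'}\rangle_{1,1}\le C\,D_aD_bF_h. \tag{10}
$$

For adjacent $a,b$ we only use $0\le D_aD_bF_h\le C$. The lower bound follows from Griffiths' inequalities.

### B. Screening by the field

Fix $0<h\le1$ and define the increasing function

$$
Y(U)=F_{Rh}(U)-F_h(U)+|U|/N. \tag{11}
$$

With the couplings of $U\cup\{a\}$,

$$
D_aY=\frac1N+\int_h^{Rh}dh'\int_0^1ds\sum_{e\in E,\ e\ni a}J_e\sum_{z\in V}\langle\sigma_e;\sigma_z\rangle_{s,h'}. \tag{12}
$$

For non-adjacent $a\ne b$, define $A_{ab}$ by replacing each covariance in (9) by the middle member of (6) and adding $1/N$. Then

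$$
D_aD_bF_h\le A_{ab}-1/N\le2D_aD_bF_h. \tag{13}
$$

We call the functions $D_aY$ and $A_{ab}$ *admissible*. Each takes values in $[1/N,C]$.

Let $\Xi\subset V$ be an auxiliary independent subset of density $q$, and put $\theta=1/(6R^2L)$.

**Lemma 2.** Every admissible $w$ can be written as $w=\sum_{W\subset V}w_W$. Each $w_W$ is non-negative, vanishes unless $W\subset U$, and is decreasing on $\{U\supset W\}$. Moreover, for every $U$,

$$
\sum_Ww_W(U)\,\mathbb E_\Xi\,e^{-\theta Y(U\setminus(W\cap\Xi))}\le e\,w(U)\,e^{-\theta Y(U)}. \tag{14}
$$

*Proof.* Insert (8) into (12), or into the definition of $A_{ab}$. Assign each term to the set $W$ formed by the sites of $Q$, $\ell$ and $\{v,v'\}$, leaving out $a$ (and $b$). Assign the constant $1/N$ to $W=\emptyset$.

A term vanishes unless $W\subset U$. On that event the factors $J_e$, $J_{e'}$, $a(Q)$ and $\prod_{e\in\ell}t_e$ do not depend on $U$, while the remaining factors decrease by (4). This proves the first assertion.

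Now fix $U$ and one of the functions $\Gamma$ that occur, at a field $h'\in[h,Rh]$. For each of its terms let $B_0=B\cap E$, and put

$$
\Phi(k)=\ln Z(J)-\ln Z(J\setminus B_0),\quad\text{evaluated at field }k.
$$

Switching on the edges of $B_0$ continuously writes $\Phi'(k)$ as a positive combination of covariances $\langle\sigma_e;\sigma_z\rangle$. By Lemma 1(i), $\Phi'(k)/k$ decreases. Comparing with its value at $k=h$ gives

$$
\Phi(h)-\Phi(h/2)\ge\frac{\Phi(Rh)-\Phi(h)}{2R^2}. \tag{15}
$$

Lower the field in (8) from $h'$ to $h/2$. The product over $\ell$ loses at most a factor $4R^2$. Write $r_B=r_{B_0}\cdot\zeta(J\setminus B)/\zeta(J\setminus B_0)$. The factor $r_{B_0}$ gains at least $e^{\Phi(h)-\Phi(h/2)}$, and no remaining factor becomes smaller. At field $h/2$ the terms sum to at most 1. Therefore, at field $h'$,

$$
\sum\mu\,\exp\frac{\Phi(Rh)-\Phi(h)}{2R^2}\le4R^2. \tag{16}
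$$

The difference $\Phi(Rh)-\Phi(h)$ is the decrease of $\ln Z_{Rh}-\ln Z_h$ caused by removing $B_0$. By Griffiths' inequalities it is at least the decrease caused by removing the sealed sites. Changing the couplings at $a$, $b$ or $v'$ alters this by at most $C$. The last term of (11) contributes at most 1.

Apply Lemma 1(ii) to (16), and then carry out the sums and integrals in (9) or (12), whose total mass is at most $CRN$. This gives

$$
\sum_Ww_W(U)\,\mathbb E_\Xi\exp\frac{Y(U)-Y(U\setminus(W\cap\Xi))}{2R^2}\le CR^3N\le N^2.
$$

Divide by $w\ge1/N$ and apply Jensen's inequality with the power $2R^2\theta=1/(3L)$. Since $(N^3)^{1/(3L)}=e$, we obtain (14). ∎

## IV. Averaging over the disorder

Set $y_a(\mathbf p)=\partial_a\bar Y(\mathbf p)$, so that $1/N\le y_a\le C$.

### A. Thinning a cluster and its trail

Let $\mathbf p^W$ equal $1-q$ on $W$ and $\mathbf p$ elsewhere.

**Lemma 3.** For admissible $w$ and $\mathbf p\in[1-q,1]^V$,

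$$
\sum_W\bar w_W(\mathbf p)\,\big[\bar Y(\mathbf p)-\bar Y(\mathbf p^W)\big]\le72R^2L^2\,\bar w(\mathbf p). \tag{17}
$$

*Proof.* Define the increasing function $\Psi(\mathbf p)=-\ln\mathbb E_{\mathbf p}e^{-\theta Y}$. Conditionally on $W\subset U$, both factors in the $W$-term of (14) are decreasing. Under the same conditioning, $U\setminus(W\cap\Xi)$ has concentrations $\mathbf p^W$. Averaging (14) and using the product inequality gives

$$
\sum_W\bar w_W(\mathbf p)\,e^{\Psi(\mathbf p)-\Psi(\mathbf p^W)}\le e\,\frac{\mathbb E_{\mathbf p}[we^{-\theta Y}]}{\mathbb E_{\mathbf p}e^{-\theta Y}}. \tag{18}
$$

We use (18) twice. First take $w=D_aY$. Since $\mathbf p^W\le\mathbf p$, the left side is at least $y_a$. Since $\theta D_aY\le1$,

$$
\partial_a\Psi=\frac{\mathbb E_{\mathbf p}\big[e^{-\theta Y(U\setminus a)}(1-e^{-\theta D_aY})\big]}{\mathbb E_{\mathbf p}e^{-\theta Y}}
\ge\frac\theta2\,\frac{\mathbb E_{\mathbf p}[D_aY\,e^{-\theta Y}]}{\mathbb E_{\mathbf p}e^{-\theta Y}}\ge\frac\theta6\,y_a .
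$$

This holds throughout $[1-q,1]^V$. Integrating from $\mathbf p^W$ to $\mathbf p$ yields

$$
\Psi(\mathbf p)-\Psi(\mathbf p^W)\ge\frac\theta6\,\big[\bar Y(\mathbf p)-\bar Y(\mathbf p^W)\big].
$$

Now insert this into (18) for a general admissible $w$. The right side is at most $C\le N^2\bar w$. Jensen's inequality with the weights $\bar w_W/\bar w$ bounds the left side of (17) by $12L\bar w/\theta$. ∎

### B. Growth with the concentration

**Lemma 4.** There is $\Lambda=CR^2L^3$ such that, for admissible $w$ and $\mathbf p\in[1-2\epsilon,1-\epsilon]^V$,

$$
\sum_xy_x\,(\partial_x\bar w)_+\le\Lambda\,\bar w. \tag{19}
$$

*Proof.* All expectations are taken at $\mathbf p$. Let $u_x=y_x$ if $\partial_x\bar w>0$, and $u_x=0$ otherwise. Define

$$
S=\sum_xu_x\frac{c_x-p_x}{p_x(1-p_x)},\qquad \pi=\sum_W\bar w_W\,\frac{\mathbf 1[W\subset U]}{\mathbb P(W\subset U)}.
$$

Every function $\psi'$ satisfies $\mathbb E[\psi'S]=\sum_xu_x\mathbb ED_x\psi'$. In particular, the left side of (19) is $\mathbb E[wS]$. The function $\pi$ is increasing. By Lemma 2 and the product inequality,

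$$
\mathbb E[w\psi']\le\mathbb E[\pi\psi']\quad\text{for every increasing }\psi'. \tag{20}
$$

*Step 1: replacing $w$ by an increasing function.* Let $\psi$ be the $L^2$ projection of $S-\pi$ onto the convex cone of increasing functions, and put $\varphi=S-\psi$. The defining properties of the projection are

$$
\mathbb E[\varphi\psi']\le\mathbb E[\pi\psi']\ \text{ for increasing }\psi',\qquad \mathbb E[\varphi\psi]=\mathbb E[\pi\psi]. \tag{21}
$$

Taking $\psi'=\pm1$ gives $\mathbb E\varphi=\mathbb E\pi$.

We claim that $\varphi$ is increasing. Fix $x$, let $k=D_xS$, which is a non-negative constant, and consider

$$
\tilde\psi=\psi-(c_x-p_x)(D_x\psi-k)_+ .
$$

Write $\psi^0,\psi^1$ for the sections at $c_x=0,1$. Then

$$
\tilde\psi^1=p_x\psi^1+(1-p_x)\min(\psi^1,\psi^0+k),\qquad
\tilde\psi^0=(1-p_x)\psi^0+p_x\max(\psi^0,\psi^1-k),
$$

and $D_x\tilde\psi=\min(D_x\psi,k)\ge0$. Thus $\tilde\psi$ is increasing and has the same average over $c_x$ as $\psi$. Since $D_x(S-\pi)\le k$, it would be strictly closer to $S-\pi$ than $\psi$ is if $D_x\psi>k$ anywhere. Hence $0\le D_x\varphi\le k\le C$.

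By (20) and (21), $\mathbb E[w\psi]\le\mathbb E[\varphi\psi]=\mathbb E[\varphi S]-\mathbb E\varphi^2$. Using $w\varphi-\varphi^2\le w^2/4\le Cw$, we get

$$
\mathbb E[wS]\le\mathbb E[w\varphi-\varphi^2]+\mathbb E[\varphi S]\le C\bar w+\sum_xy_x\,\mathbb ED_x\varphi. \tag{22}
$$

*Step 2: an anticorrelated environment.* Define the noise operator by $(\mathcal N_sY)(c)=\bar Y(\mathbf p+s(c-\mathbf p))$, and likewise for other functions. It multiplies the part of degree $j$ in the variables $c_x-p_x$ by $s^j$.

Put $\rho=\epsilon/(50L)$. For $-\rho\le s\le0$ the argument of $\bar Y$ lies in $[0,1]^V$. So $\mathcal N_s$ preserves positivity, and $\mathcal N_{-\rho}Y$ is decreasing.

Conditionally on $W\subset U$, the mean of $\mathcal N_{-\rho}Y$ is $\bar Y$ evaluated at $p_x$ off $W$ and at $p_x-\rho(1-p_x)\ge1-q$ on $W$. It is therefore at least $\bar Y(\mathbf p^W)$. From (21) and Lemma 3,

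$$
-\mathrm{Cov}(\varphi,\mathcal N_{-\rho}Y)\le-\mathrm{Cov}(\pi,\mathcal N_{-\rho}Y)\le72R^2L^2\,\bar w. \tag{23}
$$

*Step 3: a lower bound on the same covariance.* Expanding in products of the variables $c_x-p_x$ gives

$$
-\mathrm{Cov}(\varphi,\mathcal N_{-\rho}Y)=\int_{-\rho}^0ds\sum_xp_x(1-p_x)\,\mathbb E\big[D_x\varphi\;\mathcal N_sD_xY\big]. \tag{24}
$$

We use hypercontractivity in the following form [20, Ch. 10]. If every atom of each independent variable has probability at least $\epsilon$, then a function $P$ of pure degree $j$ satisfies $\|P\|_m\le(m/\epsilon)^{j/2}\|P\|_2$ for $m\ge2$.

Take $m=2L$, and let $P_j$ be the part of $D_xY$ of degree $j$. Since $0\le D_xY\le N^2y_x$, we have $\|D_xY\|_{m/(m-1)}\le e\,y_x$. By Hölder's inequality,

$$
\|P_j\|_2^2=\mathbb E[P_j\,D_xY]\le e\,y_x\|P_j\|_m ,
$$

and hypercontractivity then gives $\|P_j\|_m\le e\,y_x(m/\epsilon)^j$. For $|s|\le\rho$ it follows that

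$$
\|\mathcal N_sD_xY-y_x\|_m\le e\,y_x\sum_{j\ge1}25^{-j}\le y_x/8 .
$$

By Markov's inequality, $\mathcal N_sD_xY\ge y_x/2$ except with probability at most $4^{-m}\le N^{-2}$.

Both factors in the expectation in (24) are non-negative, $D_x\varphi\le C$, and $p_x(1-p_x)\ge\epsilon/2$. Therefore

$$
-\mathrm{Cov}(\varphi,\mathcal N_{-\rho}Y)\ge\frac{\rho\epsilon}4\Big(\sum_xy_x\,\mathbb ED_x\varphi-\frac CN\Big). \tag{25}
$$

Combining (22), (23) and (25) with $\bar w\ge1/N$ proves (19). ∎

## V. Flow in the space of concentrations

Let $T^h(\mathbf p)$ be the Hessian matrix of $\bar F_h$. It is symmetric, with zero diagonal and non-negative entries $\mathbb ED_aD_bF_h$. We bound its operator norm.

### A. One step in the field

Consider the flow

$$
\frac{dp_a}{ds}=-y_a(\mathbf p),\qquad 0\le s\le1/\Lambda. \tag{26}
$$

It lowers each concentration by at most $C/\Lambda$.

**Lemma 5.** If $0<h\le1$ and the flow stays in $[1-2\epsilon,1-\epsilon]^V$, then

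$$
\|T^h(\mathbf p(0))\|\le6\max_s\|T^{Rh}(\mathbf p(s))\|+CR^2L^4. \tag{27}
$$

*Proof.* Call the norm on the left $\lambda$ and the maximum on the right $\lambda'$. By the Perron–Frobenius theorem, $\lambda$ has a unit eigenvector $v$ with non-negative entries.

Lemma 4 with $w=A_{ab}$ gives $d\bar A_{ab}/ds\ge-\Lambda\bar A_{ab}$. So $\bar A_{ab}$ loses at most a factor $e$ along the flow. By (13), for non-adjacent $a,b$,

$$
T^h_{ab}(\mathbf p(s))\ge\tfrac16\,T^h_{ab}(\mathbf p(0))-1/N.
$$

The entries for adjacent sites form a matrix of bounded norm. Hence

$$
v\cdot T^h(\mathbf p(s))\,v\ge\lambda/6-C. \tag{28}
$$

Next, $\partial_by_a=T^{Rh}_{ab}-T^h_{ab}$. Put $M_{ab}=(T^h_{ab}-T^{Rh}_{ab})_+$. Lemma 4 with $w=D_aY$ gives

$$
\frac{dy_a}{ds}\ge\sum_bM_{ab}\,y_b-\Lambda y_a .
$$

The matrix $M$ is symmetric and non-negative. The arithmetic–geometric mean inequality and (28) therefore imply

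$$
\frac d{ds}\sum_av_a^2\ln y_a\ge\frac12\sum_{a,b}M_{ab}\Big(v_a^2\frac{y_b}{y_a}+v_b^2\frac{y_a}{y_b}\Big)-\Lambda
\ge v\cdot Mv-\Lambda\ge\frac\lambda6-\lambda'-\Lambda-C .
$$

Since $1/N\le y_a\le C$, the sum on the left changes by at most $2L$. Integrating over a time $1/\Lambda$ gives $\lambda/6\le\lambda'+\Lambda+C+2L\Lambda$, which proves (27). ∎

### B. Proof of Theorem 1

*Large fields.* The functions $\sigma_x+\sigma_{x'}\pm\sigma_x\sigma_{x'}$ are increasing, so FKG gives

$$
\langle\sigma_x\sigma_{x'};\sigma_z\sigma_{z'}\rangle\le\langle\sigma_x+\sigma_{x'};\sigma_z+\sigma_{z'}\rangle .
$$

By GHS, $\sum_z\langle\sigma_x;\sigma_z\rangle=\partial_h\langle\sigma_x\rangle\le1/h$. Use (10) and $\mathbb P(a,b\in U)\ge1/4$. For $h\ge1$ and $\mathbf p\in[1-2\epsilon,1-\epsilon]^V$, all row sums of $T^h$ are then bounded, and so $\|T^h\|\le C$.

*Fields $N^{-2}\le h<1$.* Start at $p_x=1-\epsilon$ for all $x$. Apply Lemma 5 at the fields $h,Rh,R^2h,\dots$, restarting each time from a point where the maximum in (27) is attained. After $k\le2\sqrt L+1$ steps the field is at least 1.

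Each concentration decreases in total by at most $Ck/\Lambda\le\epsilon$, so the lemma applies at every step. Since $2\ln6+2<6$,

$$
\|T^h\|\le C\,6^kR^2L^4\le Ce^{6\sqrt L}\qquad\text{at }p_x\equiv1-\epsilon. \tag{29}
$$

*Fields $0\le h<N^{-2}$.* Here $|F_h-F_{N^{-2}}|\le1/N$. The Hessians differ by at most $4/N$ in each entry, so (29) still holds.

*Return to the energy.* Only $O(|V|)$ pairs of edges lie within bounded distance of each other. For the remaining pairs we use (10). Thus, at concentration $1-\epsilon$,

$$
\mathbb E\langle H;H\rangle\le C|V|+C\sum_{a,b}T^h_{ab}\le C|V|e^{6\sqrt L}.
$$

For the actual concentration $p\le1-\epsilon$, write $c_x=c'_xc''_x$ with independent factors of means $p/(1-\epsilon)$ and $1-\epsilon$. Apply the last bound to the subgraph occupied by $c'$, and average over $c'$. This proves (2). ∎

## VI. Thermodynamic limit and critical exponents

*Proof of Theorem 2.* Let $f_n$ be $\mathbb EF_h/n^d$ in a cube of side $n$. Cutting a large cube into cubes of side $n$ shows that $|f-f_n|\le C/n$. Theorem 1 gives

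$$
0\le\partial_K^2f_n\le Ce^{6\sqrt{d\ln n}}.
$$

Taking $n=\lceil t^{-2}\rceil$ and using $6\sqrt2<9$ proves (3).

The second difference in (3) is a non-negative convex function of $t$. Its right derivative at $t$ is therefore at most its value at $2t$ divided by $t$:

$$
\partial_K^+f(K+t,h)-\partial_K^-f(K-t,h)\le4t\,\Omega(t). \tag{30}
$$

Letting $t\to0$ proves differentiability. If the specific heat were at least $c|\tau|^{-\alpha}$ on one side of $T_c$, with $c,\alpha>0$, the energy would change by an amount of order at least $t^{1-\alpha}$. This contradicts (30). ∎

Because (3) is uniform in $h$, it also constrains the magnetic exponents, by a convexity argument in the manner of Griffiths [21]. Let $m(K,h)$ be the magnetization of the occupied spins and $\chi(K)=\lim_{h\downarrow0}m/h$. Suppose that

$$
m(K_c+t,0^+)=t^{\beta+o(1)},\qquad \chi(K_c-t)=t^{-\gamma+o(1)},\qquad m(K_c,h)=h^{1/\delta+o(1)}.
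$$

Put $I(K)=\int_0^hm(K,h')\,dh'\ge0$. It differs from $f(K,h)-f(K,0)$ by a term independent of $K$, so its second differences are at most $t^2\Omega(t)$. Monotonicity and concavity of $m$ in $h$ give

$$
h\,m(K_c+t,0^+)\le I(K_c+t)\le2h\,m(K_c,h)+t^2\Omega(t),
$$

$$
\tfrac12h\,m(K_c,h)\le I(K_c)\le h^2\chi(K_c-t)+t^2\Omega(t).
$$

Take $h^{1+1/\delta}=t^2$ in the first line and $h=t^{1+\gamma/2}$ in the second. We obtain

$$
\beta(\delta+1)\ge2,\qquad \gamma\ge2\,\frac{\delta-1}{\delta+1}. \tag{31}
$$

The table compares the bounds with the published three-dimensional estimates, converted by the usual scaling laws.

| | $\alpha$ | $\beta(\delta+1)$ | $\gamma-2\frac{\delta-1}{\delta+1}$ |
|---|---|---|---|
| Pure Ising model, values quoted in [1] | $0.109$ | $1.89$ | $-0.07$ |
| RIM, Monte Carlo [3] | $-0.049$ | $2.05$ | $0.03$ |
| RIM, proved here | $\le0$ | $\ge2$ | $\ge0$ |

## VII. Conclusions

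Any non-zero concentration of quenched vacancies excludes a power divergence of the specific heat of an Ising ferromagnet. In three dimensions the accepted pure exponents violate all three bounds in the table, so no diluted model can have them. The change of exponents reviewed in Ref. [1] thus follows from $\alpha>0$ for the pure model alone, independently of any resummation for the diluted one. The positivity of the pure exponent is a numerical input and is not proved here.

The proof does not determine the values of the RIM exponents. It also does not show that the specific heat is bounded or that $\alpha$ is strictly negative. Since $\alpha=0$ is expected for $d=2$ and $d\ge4$, strict negativity in $d=3$ should require an argument specific to that dimension.
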